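\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Ham}{\mathrm{Ham}}

\title[Discs of negative Maslov index and spaces of Lagrangian tori]
{Discs of negative Maslov index and the topology of spaces of Lagrangian tori}
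\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lagrangian knot problem in families asks for the topology of the space of
Lagrangians Hamiltonian isotopic to a given one. For every non-monotone product
torus in $\R^{2n}$, $n\ge 2$, we construct a sphere of infinite order in this
space which is contractible in the space of all Lagrangian tori. In $\R^4$, the
dimension of the sphere jumps whenever the ratio of the two areas crosses an
integer. For a generic product torus in $\R^{2n}$, $n\geq 3$, we prove that no
homotopy group of the Hamiltonian isotopy class is finitely generated. In any
given degree, the same happens for suitable tori in every closed symplectic
manifold of dimension at least six.

The spheres link loci of holomorphic discs of negative Maslov index, which Auroux
identified as a source of inconsistent wall-crossing. We deform the areas until
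these discs can no longer exist. The linking sphere survives, and the
inconsistency becomes an obstruction to contracting it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lagrangian knots in families}
Let $(M,\omega)$ be a closed symplectic manifold or the standard
$\R^{2n}=\C^n$, and let $\LL(M)$ be the space of embedded Lagrangian tori in $M$,
with the $C^\infty$ topology. We write $\HH(L)$ for the Hamiltonian isotopy class
of $L\in\LL(M)$, topologized as a quotient of the group $\Ham_c(M)$ of compactly
supported Hamiltonian diffeomorphisms. Its homotopy groups can be computed using
{\em exact families}, that is, smooth families of Lagrangian tori whose flux
vanishes along every path. The basic examples are the product tori
$$T(\ba)=\{x\in\C^n\,|\,\pi|x_i|^2=a_i\text{ for all }i\},
\qquad \ba=(a_1,\dots,a_n)\in\R_{>0}^n.$$

The Lagrangian knot problem goes back to Arnold \cite{Ar}; see \cite{PS} for a
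survey. Most work on it concerns connected components. The space $\LL(\R^4)$ is
connected \cite{DGI}, but splits into many Hamiltonian isotopy classes. Chekanov
classified the product tori and found the first exotic torus \cite{Ch}. There are
infinitely many exotic tori in $\R^6$ \cite{Au15}, and in every Darboux ball of
dimension at least six \cite{BrLocal}. A recent preprint classifies the monotone
tori in $\CP^2$ \cite{CP2}.

Much less is known in families. Eliashberg and Polterovich showed that the space
of Lagrangian planes in $\R^4$ which are standard at infinity is contractible
\cite{EP}. For closed Lagrangians, the available results mainly concern loops,
which have been studied through their monodromy and flux \cite{Ch,Yau,BrProbes,BCL},
their Hofer length \cite{AS}, and action integrals \cite{PV}. To our knowledge,
the following two questions have remained open even for product tori.
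\begin{enumerate}
\item Can an exact family of tori be knotted, in the sense that it is
contractible through Lagrangian tori but not through exact families? That is, can
$$K_k(L):=\ker\bigl(\pi_k\HH(L)\to\pi_k\LL(M)\bigr)$$
be nontrivial for $k\ge 1$?
\item Are the groups $\pi_k\HH(L)$ finitely generated?
\end{enumerate}
We settle both questions, in every degree. The answers are yes and no,
respectively.

\subsection{Knotted spheres of product tori}
We say that a map from a sphere has {\em infinite order} if its homotopy class
does, for some (hence any) choice of base point.

\begin{theorem}\label{thm:jump}
Let $n\ge 2$ and $N\geq 2$, and fix $a_2,\dots,a_{n-1}\ge a>0$. There are maps
$$S^{2N-2}\to\HH\bigl(T(b,a,a_2,\dots,a_{n-1})\bigr),$$
depending smoothly on $b\in((N-1)a,(N+1)a]$, which have infinite order for
$b\le Na$ and are null-homotopic for $b>Na$.

In particular, for every non-monotone product torus $L$, some group $K_k(L)$ is
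infinite. For $T(a,b)\subset\R^4$ with $a<b$, one can take
$k=2\lceil b/a\rceil-2$.
\end{theorem}

This is a Lagrangian counterpart of the jumps found by Abreu and McDuff \cite{AM}
in the homotopy groups of the symplectomorphism group of $S^2\times S^2$.

Let $\Gamma(\ba)\subset\R$ be the group generated by the differences $a_i-a_j$.
When $n\geq 3$, it is non-cyclic for all $\ba$ outside a countable union of
hyperplanes.

\begin{theorem}\label{thm:infinite}
Let $L=T(\ba)\subset\R^{2n}$, with $\Gamma(\ba)$ non-cyclic, and let $k\ge 1$. Then
$K_k(L)$ is not contained in any finitely generated subgroup of $\pi_k\HH(L)$. If
$k\ge 2$, then $K_k(L)$ has infinite rank.
\end{theorem}

For instance, no homotopy group of the space of tori Hamiltonian isotopic to
$T(1,2,\sqrt2)\subset\R^6$ is finitely generated.

\begin{corollary}\label{cor:stab}
For $L$ as in Theorem \ref{thm:infinite}, let $G\subset\Ham_c(\R^{2n})$ be the
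stabilizer of $L$. Then $\pi_0G$ is not finitely generated, and $\pi_jG$ has
infinite rank for all $j\ge1$.
\end{corollary}

These results have analogues in closed manifolds, including in dimension four.

\begin{theorem}\label{thm:closed}
Fix $k\geq 1$. The conclusions of Theorem \ref{thm:infinite} in degree $k$ also
hold in the following cases.

$(1)$ $M$ is closed, $\Gamma(\ba)$ is non-cyclic, and $L$ is the image of $T(t\ba)$
in a given Darboux ball, for any sufficiently small $t>0$.

$(2)$ $M=S^2\times S^2$ with factors of different areas, $k$ is even, and $L$ is a
suitable toric fiber.
\end{theorem}

\begin{remark*}
We do not determine the full homotopy type of $\HH(L)$, and our method gives no
information when $L$ is monotone.
\end{remark*}

\subsection{A wall-crossing perspective}
The idea of the proof comes from Auroux's study of SYZ fibrations whose fibers
bound discs of negative Maslov index \cite{Au23}. He proposes that, in a family of
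tori, the discs of index $2-2i$ define an $i$-cochain $W^{(i)}$ on the parameter
space with values in polyvector fields. These cochains should satisfy a family
version of Fukaya's master equation \cite{FuLoop}. According to that equation,
$W^{(i)}$ fails to be closed by the term $\iota_{dW^{(0)}}W^{(i+1)}$, because a
disc of index $2-2i$ can break into discs of indices $2$ and $-2i$. He exhibits
this for $i=1$ on a blowup of a toric variety, where the wall-crossing
transformations around a locus of index $-2$ discs do not compose to the identity.

Suppose then that discs in a class $\beta_0$ of negative index occur along a locus
$Z$ of parameters, and let $\beta_1$ be the class of the smallest disc of index
$2$. A sphere linking $Z$ should carry a nonzero count of discs in the class
$\beta_0+\beta_1$. This count is not a homotopy invariant: the sphere bounds a ball
meeting $Z$. Now deform the sphere until
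\begin{equation}\label{eq:window}
\omega(\beta_0)<0<\omega(\beta_0+\beta_1).
\end{equation}
The count is still nonzero, but the class which accounted for it can no longer be
represented. The deformed sphere should therefore be essential.

In Section \ref{s:family} we build such spheres in every dimension $k$, using
iterated affine blowups of $\C^n$. Here $\beta_0$ has Maslov index
$-2\lceil k/2\rceil$. The main step is to find K\"ahler forms satisfying
\eqref{eq:window} on the complement of $Z$. In Section \ref{s:counts} we show that
a disc of area at most $\omega(\beta_0+\beta_1)$ persists under all homotopies of
the sphere. When $\Gamma(\ba)$ is non-cyclic, this area can be made arbitrarily
small within one Hamiltonian isotopy class, which is incompatible with finite
generation. The master equation serves only as a guide. The Floer theory used in
the proofs is the published theory of a single Lagrangian, recalled in
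\S\ref{ss:review}.

Several ingredients have precedents. Spheres of symplectic forms linking loci of
closed curves of negative index appear in Kronheimer's work \cite{Kr}; see also
\cite{AM,Buse}. Smirnov \cite{Sm} used family invariants in infinitely many classes
to obtain infinitely generated symplectic mapping class groups, following
Sheridan and Smith's examples \cite{SS}. Our K\"ahler forms are built from
polynomials without zeroes on the torus, as in the work of Duval and Sibony
\cite{DS}. The least area of a nontrivial disc count was studied as an invariant
of a single Lagrangian by Shelukhin, Tonkonog and Vianna \cite{STV}.

\section{A family of tori}\label{s:family}

\subsection{The geometric setup}
We use coordinates $x=(z,w_1,\dots,w_{n-1})$ on $\C^n$. Fix $k\ge1$, and assume
$n\ge 3$ if $k$ is odd. Set
$$\begin{cases} r=1,\quad N_1=j+1 & \text{if } k=2j,\\
r=2,\quad N_1=j,\ N_2=1 & \text{if } k=2j-1,\end{cases}$$
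and $N_i=0$ for $i>r$. Thus $N:=\sum N_i=j+1\geq 2$ and $k=2N-r-1$.

Let $\CC\simeq\C^N$ be the space of $r$-tuples $c=(c_1,\dots,c_r)$ of polynomials
in $z$ with $\deg c_i<N_i$, with the Euclidean norm on coefficients. We put $c_i=0$
for $i>r$. For $c\in\CC$, define
\begin{equation}\label{eq:Lc}
u_i=z^{N_i}w_i+c_i(z),\qquad L_c=\{|z|=|u_1|=\dots=|u_{n-1}|=1\}\subset\C^n.
\end{equation}
The functions $z,u_1,\dots,u_{n-1}$ are coordinates on $\{z\ne0\}$. Hence $L_c$ is
a totally real torus, and they identify it with $T^n=(S^1)^n$. Let
$\beta_0,\dots,\beta_{n-1}$ be the corresponding basis of
$H_2(\C^n,L_c)\simeq H_1(L_c)$. The standard holomorphic volume form is
$$z^{1-N}u_1\cdots u_{n-1}\;d\log z\wedge d\log u_1\wedge\dots\wedge d\log u_{n-1},$$
so the Maslov indices are
\begin{equation}\label{eq:maslov}
\mu(\beta_0)=2-2N,\qquad \mu(\beta_i)=2\quad (i\geq 1).
\end{equation}

Let $Z\subset\CC$ be the set where each of $c_1,\dots,c_r$ is a constant of modulus
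one. This is a torus of real codimension $2N-r=k+1\geq 2$. For $c\in Z$, the unit
disc in the $z$-axis has boundary on $L_c$ and represents $\beta_0$.

\subsection{Holomorphic discs}
In this subsection, discs are holomorphic for the standard complex structure $J_0$.

\begin{lemma}\label{l:discs}
$(1)$ Along a holomorphic disc with boundary on $L_c$, the functions $z$ and $u_i$
are finite Blaschke products. If their degrees are $q$ and $m_i$, the disc
represents $q\beta_0+\sum m_i\beta_i$. It is constant if all these degrees vanish.

$(2)$ If $i\le r$ and $c_i$ is not a constant of modulus one, then $m_i\ge q$.

$(3)$ Up to reparametrization, the discs with $q=1$ correspond to the tuples of
Blaschke products $u_i(z)$ such that $u_i\equiv c_i \bmod z^{N_i}$.
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from \eqref{eq:Lc}; in (3) we use $z$ as the coordinate on
the domain.

For (2), we may assume $q\geq 1$. Along the disc, $u_i-c_i(0)$ is divisible by $z$.
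So $u_i$ takes the value $c_i(0)$ at least $q$ times, counted with multiplicity. If
$u_i$ is non-constant, this gives $m_i\geq q$. Otherwise $u_i\equiv c_i(0)$ has
modulus one, and $c_i(z)-c_i(0)=-z^{N_i}w_i$ along the disc. Since $\deg c_i<N_i$,
comparing orders of vanishing at a zero of $z$ shows that $c_i$ is constant. This
contradicts the assumption.
\end{proof}

\subsection{K\"ahler forms with prescribed areas}
We want to make $L_c$ Lagrangian in such a way that $\beta_0$ has area $p$ and
$\beta_i$ has area $a_i$, where
\begin{equation}\label{eq:params}
0<a:=a_1\le a_i\le A\quad (1\le i\le n-1),\qquad a_2>a\ \text{ if } r=2.
\end{equation}
Here $A$ is an upper bound, used only to control the size of the construction. On
$Z$ we must have $p>0$. We show that away from $Z$ every $p>-a$ is possible. Set
\begin{equation}\label{eq:b}
b=p+\textstyle\sum N_ia_i,
\end{equation}
and note that $p>-a$ implies $b>a$. Let $\omega_0$ be the standard symplectic form.

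\begin{proposition}\label{prop:kahler}
Let $P_0\subset\CC\setminus Z$ and $P_1\subset\CC$ be compact sets with $0\in P_0$,
and let $A>0$. There is a ball $\BB\subset\C^n$ centered at the origin with the
following property. For all $a_i$ satisfying \eqref{eq:params}, there are
diffeomorphisms $\psi_{c,p}$ of $\C^n$, depending smoothly on
$$(c,p)\in \bigl(P_0\times(-a,A]\bigr)\cup \bigl(P_1\times(0,A]\bigr),$$
such that:
\begin{enumerate}
\item $L_{c,p}:=\psi_{c,p}(L_c)$ is a Lagrangian torus in $(\BB,\omega_0)$, and the
areas of $\beta_0,\beta_1,\dots,\beta_{n-1}$ are $p,a_1,\dots,a_{n-1}$;
\item $J_{c,p}:=(\psi_{c,p})_*J_0$ is compatible with $\omega_0$, and equals $J_0$
outside $\BB$;
\item $L_{0,p}$ is Hamiltonian isotopic to $T(b,a_1,\dots,a_{n-1})$ inside $\BB$.
\end{enumerate}
\end{proposition}

A function $F:L_c\to\C^*$ has a {\em winding vector} in $\Z^n$, formed by its
winding numbers along $\partial\beta_0,\dots,\partial\beta_{n-1}$. The winding
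vectors of $z,u_1,\dots,u_{n-1}$ are the standard basis $e_0,\dots,e_{n-1}$. The
following lemma is what allows $p$ to be negative.

\begin{lemma}\label{l:poly}
For every $c\notin Z$ there is a polynomial $F$ on $\C^n$, without zeroes on $L_c$,
whose winding vector is $-e_0+\nu e_i$ for some $i\in\{1,\dots,r\}$ and
$\nu\in\{0,1\}$.
\end{lemma}

\begin{proof}
Choose $i\le r$ such that $c_i$ is not a constant of modulus one, and let
$\gamma=c_i(0)$. If $|\gamma|\ne1$, take $F=(u_i-\gamma)/z$. This is a polynomial,
with winding vector $-e_0+e_i$ if $|\gamma|<1$ and $-e_0$ if $|\gamma|>1$.

If $|\gamma|=1$, write $c_i=\gamma+\gamma'z^l+O(z^{l+1})$ with $\gamma'\ne0$ and
$1\le l<N_i$. Let $\lambda=\gamma'/|\gamma'|$, and let $s>1$ satisfy
$s-s^{-1}=|\gamma'|$. The function
$$g(z)=s\,\frac{s^{-1}\gamma+\lambda z^l}{1+s^{-1}\bar\gamma\lambda z^l}
=\gamma+\gamma'z^l+O(z^{l+1})$$
is $s$ times a Blaschke product of degree $l$. A Taylor polynomial $\tilde g$ of $g$
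of high degree therefore has modulus greater than $1$ and winding number $l$ on the
unit circle. Since $l+1\le N_i$, the quotient $F=(u_i-\tilde g(z))/z^{l+1}$ is a
polynomial. On $L_c$ we have $|u_i|<|\tilde g|$. So $F$ has no zeroes there, and has
the same winding vector as $\tilde g/z^{l+1}$, which is $-e_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kahler}]
Normalize $d^c$ by $d^c\log|z|=d\arg z/2\pi$, so that
$\omega_0=dd^c(\frac\pi2|x|^2)$. We let $c$ range over a bounded neighborhood of
$P_0\cup P_1$, and choose $R$ such that all the $L_c$ lie in $\{|x|<R-1\}$. Call a
smooth function $\rho$ on $\{|x|\le R+1\}$ {\em admissible} for $(c,p)$ if it is
strictly plurisubharmonic and $d^c\rho|_{L_c}$ is closed, with periods
$(p,a_1,\dots,a_{n-1})$. The admissible functions form a convex set.

\smallskip
{\em Step 1: admissible functions.} Let $F$ be a polynomial without zeroes on
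$L_c$. Put $\rho_F=h(\log|F|)$, where $h$ is smooth, convex, nondecreasing,
constant near $-\infty$, and equal to the identity near $\log|F|(L_c)$. Then
$\rho_F$ is smooth and plurisubharmonic. The form $d^c\rho_F|_{L_c}$ is closed, and
its periods are given by the winding vector of $F$.

Next, let $\chi(z)$ be a cut-off function equal to $1$ near $0$ and supported in
$\{|z|<\frac12\}$, and set
$$\rho^0_c=|z|^2+\textstyle\sum|u_i|^2+\delta\chi(z)\sum|w_i|^2.$$
For small $\delta>0$ this is strictly plurisubharmonic on $\{|x|\le R+1\}$. This is
clear near $z=0$, and holds elsewhere because $(z,u)$ are coordinates. The form
$d^c\rho_c^0|_{L_c}$ is closed, with periods $(2,\dots,2)$.

By Lemma \ref{l:poly}, we can cover $P_0$ by finitely many open sets, on each of
which a single polynomial $F$ has no zeroes on $L_c$ and has winding vector
$-e_0+\nu e_i$. Choose smooth functions $\tau$ and $\epsilon$ of $p>-a$ with
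$$\max(0,-p)<\tau<a,\qquad 0<2\epsilon<\min(p+\tau,a-\tau).$$
For $c$ in such an open set, the function
$$\epsilon\rho^0_c+\tau\rho_F+(p+\tau-2\epsilon)\rho_z
+\sum_{l=1}^{n-1}(a_l-\nu\delta_{il}\tau-2\epsilon)\rho_{u_l}$$
is admissible, since all its coefficients are positive. For $p>0$ and $c$ near
$P_1$, use the same formula with $\tau=0$ and $0<2\epsilon<\min(p,a)$. A partition
of unity in $(c,p)$ now gives a smooth family of admissible functions $\rho_{c,p}$.
All coefficients are at most $2A$ for $p\le A$. So $\sup|\rho_{c,p}|$ is bounded in
terms of $P_0$, $P_1$ and $A$.

\smallskip
{\em Step 2: passing to the standard form.} Take the regularized maximum of
$\rho_{c,p}$ and $\frac\pi2C^2(|x|^2-R^2)$. If $C$ is large in terms of the above
bound, it agrees with the first function for $|x|\le R-1$ and with the second near
$|x|=R+1$. Extending by the second function and applying $dd^c$ gives a K\"ahler
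form $\omega_{c,p}$ on $\C^n$. The torus $L_c$ is Lagrangian for this form, with
the desired areas.

The difference $\omega_{c,p}-C^2\omega_0$ is $dd^c$ of a function supported in
$\{|x|<R+1\}$. Moser's method along the linear path gives a diffeomorphism
supported in that ball which takes $\omega_{c,p}$ to $C^2\omega_0$. Let $\psi_{c,p}$
be its composition with dilation by $C$, and let $\BB$ be the ball of radius
$C(R+1)$. Then (1) and (2) hold.

\smallskip
{\em Step 3: the torus at $c=0$.} We have $L_0=\{|z|=|w_i|=1\}$, and $w_i$ winds
$-N_i$ times along $\partial\beta_0$. By \eqref{eq:b}, the function
$\rho^*=\frac12(b|z|^2+\sum a_i|w_i|^2)$ is admissible for $(0,p)$. It is also
bounded in terms of $A$, so we may assume that $C$ is large enough for it. Since
$\rho^*$ is invariant under the standard torus action, Step 2 applied to $\rho^*$
yields an equivariant diffeomorphism. This maps $L_0$ to an orbit, which the areas
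identify as $T(b,a_1,\dots,a_{n-1})$. Applying Step 2 to the segment from
$\rho_{0,p}$ to $\rho^*$ gives a Lagrangian isotopy in $\BB$ with constant areas.
Such an isotopy is Hamiltonian, which proves (3).
\end{proof}

\subsection{The linking sphere: discs of least area}\label{ss:sphere}
Let $\mathbf 1=(1,\dots,1)\in Z$. For a small $\eta\in(0,1)$ depending only on $k$,
consider the normal slice to $Z$ and its boundary:
$$D=\{c\in\CC\,|\,c_i(0)\in\R\text{ for all }i,\ \|c-\mathbf 1\|\le\eta\},\qquad
S=\partial D\simeq S^k.$$
We have $D\cap Z=\{\mathbf 1\}$. Apply Proposition \ref{prop:kahler} with $P_1=D$,
taking $P_0$ to be the union of $S$ and a path from $S$ to $0$ in
$\CC\setminus Z$. For fixed $p$, the areas do not depend on $c$, so the tori
$L_{c,p}$ form an exact family. We obtain maps
\begin{equation}\label{eq:sigma}
\sigma_p:S\to\HH\bigl(T(b,a_1,\dots,a_{n-1})\bigr),\qquad c\mapsto L_{c,p}
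\qquad(-a<p\le A).
\end{equation}
For $p>0$, $\sigma_p$ extends to an exact family over $D$. Varying $p$, we see that
{\em every $\sigma_p$ is null-homotopic in $\LL(\BB)$.}

\begin{proposition}\label{prop:least}
Assume $-a<p<0$, and set $E=a+p\in(0,a)$.

$(1)$ For $c\in S$, every non-constant $J_{c,p}$-holomorphic disc with boundary on
$L_{c,p}$ has area at least $E$, with equality only in the class
$\beta_0+\beta_1$.

$(2)$ The moduli space $\M$ of pairs consisting of $c\in S$ and a disc in this class
is regular as a parametrized moduli space.

$(3)$ Let $\M_1$ be the corresponding space with one boundary marked point. The
evaluation map $ev:\M_1\to T^n$ is a diffeomorphism onto $T^n$ if $r=1$, and onto
the subtorus $\{u_2=1\}$ if $r=2$. In particular, $ev_*[\M_1]\ne0$ in
$H_*(T^n;\R)$.
\end{proposition}

\begin{proof}
Using $\psi_{c,p}$, we may work with $J_0$-holomorphic discs on $L_c$.

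(1) In the notation of Lemma \ref{l:discs}, the area is $qp+\sum m_ia_i$. If $q=0$,
this is at least $a>E$. If $q\geq 1$, then $m_i\ge q$ for some $i\le r$, because
$c\notin Z$. The area is then at least $q(p+a_i)\geq E$. By \eqref{eq:params},
equality requires $q=1$, $i=1$, $m_1=1$, and $m_l=0$ for $l\geq 2$.

(3) By Lemma \ref{l:discs}(3), a point of $\M$ consists of an automorphism $u_1$ of
the unit disc and constants $u_2,\dots,u_{n-1}\in S^1$, such that the truncated
Taylor expansions $c_i=u_i\bmod z^{N_i}$ define a point of $S$. If $r=2$, this
forces $u_2=1$. Moreover $t=u_1(0)\in(-1,1)$ must be real, so
$$u_1(z)=\frac{t+\lambda z}{1+t\lambda z}
=t+(1-t^2)\sum_{l\ge1}(-t)^{l-1}\lambda^lz^l$$
for some $\lambda\in S^1$. The remaining condition $\|c-\mathbf 1\|=\eta$ reads
\begin{equation}\label{eq:radius}
f(t):=(1-t)\Bigl(1+(1+t)^2\sum_{l=1}^{N_1-1}t^{2l-2}\Bigr)^{1/2}=\eta.
\end{equation}
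We have $f(t)\ge 1-t$, $f(1)=0$ and $f'(1)<0$. Hence for small $\eta$ there is
exactly one solution $t$, and it satisfies $f'(t)\neq0$.

Thus $\M$ is a torus of dimension $n-r$, with coordinates $\lambda$ and $u_i$ for
$i>r$. Evaluation at a boundary point $z$ gives $(z,u_1(z),u_2,\dots,u_{n-1})$. For
fixed $z\in S^1$, the map $\lambda\mapsto u_1(z)$ is a diffeomorphism of $S^1$. This
proves (3).

(2) By \eqref{eq:maslov}, the expected dimension of $\M$ is
$$k+n-3+\mu(\beta_0+\beta_1)=(2N-r-1)+n-3+(4-2N)=n-r.$$
It suffices to show that the kernel of the linearized problem, modulo
reparametrization, also has dimension $n-r$.

An element of the kernel consists of $\dot c\in T_cS$ and holomorphic functions
$\dot z,\dot w_i$ satisfying the linearized boundary conditions. The condition on
$\dot z$ says that it is an infinitesimal automorphism of the disc, so we may
assume $\dot z=0$. Then $\dot u_i=z^{N_i}\dot w_i+\dot c_i$ is holomorphic,
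determines $\dot w_i$ and $\dot c_i$, and satisfies
$\mathrm{Re}(\bar u_i\dot u_i)=0$ on the boundary. Hence $\dot u_1$ is tangent to
the group of automorphisms of the disc, and $\dot u_i$ is a constant tangent to
$S^1$ for $i\geq 2$.

Now use $\dot c\in T_cS$. Since $\dot c_i(0)$ is real, $\dot u_2=0$ if $r=2$, and
$\dot u_1$ comes from a variation of $(t,\lambda)$. Finally $f'(t)\dot t=0$ by
\eqref{eq:radius}, so $\dot t=0$. This leaves exactly $n-r$ dimensions.
\end{proof}

\section{Homotopy groups from family disc counts}\label{s:counts}

Along a homotopy of $\sigma_p$, discs of area less than $E$ may appear, together
with their multiple covers. So we cannot argue by a naive cobordism of moduli
spaces. Instead, we assemble the family into a single Lagrangian and consider its
Floer-theoretic obstruction.

\subsection{A brief review of obstructions}\label{ss:review}
Let $\Lambda$ be a closed, oriented, spin Lagrangian in a closed symplectic
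manifold $(X,\Omega)$. Fix a tame almost complex structure $J$ and an energy bound
$E'>0$. Fukaya, Oh, Ohta and Ono \cite{FOOO} associate to these data a filtered
$A_\infty$-algebra. We use its de Rham model \cite{FuCyclic},
\cite[Chapters 21--22]{FOOOKur}. This is a $\Z/2$-graded filtered
$A_\infty$-structure
$$\m_l=\textstyle\sum_\beta \sT^{\Omega(\beta)}\m_{l,\beta},\qquad l\geq 0,$$
on the differential forms on $\Lambda$, with coefficients in the Novikov ring
modulo $\sT^{E'}$. It has the following properties.
\begin{itemize}
\item[(a)] Up to sign, $\m_{1,0}$ is the exterior derivative and $\m_{2,0}$ is the
wedge product. The other $\m_{l,0}$ vanish. The remaining terms are indexed by the
finitely many classes of non-constant stable $J$-holomorphic discs of area less
than $E'$.
\item[(b)] Suppose the non-constant stable discs of least area have smooth domain,
have no automorphisms, and are regular. Then the sum of the corresponding
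$\m_{0,\beta}$ is a closed form. Up to sign, it is Poincar\'e dual to the image
under evaluation of the fundamental class of their moduli space with one boundary
marked point.
\item[(c)] The structures defined by different choices of $J$ and of perturbations
are related by filtered $A_\infty$-isomorphisms.
\end{itemize}
We say that $\Lambda$ is {\em unobstructed modulo $\sT^{E'}$} if there is an odd
element $\bb$ of positive valuation such that
\begin{equation}\label{eq:MC}
\textstyle\sum_{l\geq 0}\m_l(\bb,\dots,\bb)\equiv0 \mod \sT^{E'}.
\end{equation}
A filtered $A_\infty$-homomorphism $\mathfrak f$ maps a solution $\bb$ to the
solution $\sum_l\mathfrak f_l(\bb,\dots,\bb)$. By (c), this notion therefore
depends only on $(X,\Omega,\Lambda)$ and the spin structure.

\subsection{Persistence of small discs}

\begin{proposition}\label{prop:persist}
Let $(M,\omega)$ be closed, and let $(L_s)_{s\in S^k}$ be an exact family of tori in
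a Darboux ball, with total space identified with $S^k\times T^n$. Let $(J_s)$ be a
family of compatible almost complex structures, and $E>0$. Assume that:
\begin{itemize}
\item non-constant $J_s$-holomorphic spheres have area greater than $E$, and
non-constant $J_s$-holomorphic discs on $L_s$ have area at least $E$;
\item the discs of area $E$ have no automorphisms and form a regular parametrized
moduli space, with $ev_*[\M_1]\neq0$ in $H_*(T^n;\R)$.
\end{itemize}
Let $(L'_s)$ be freely homotopic to $(L_s)$ through exact families, and let $J'$ be
any compatible almost complex structure. Then there is a non-constant
$J'$-holomorphic sphere, or disc with boundary on some $L'_s$, of area at most $E$.
\end{proposition}

\begin{proof}
Suppose not. By Gromov compactness, there is $E'>E$ such that all these
$J'$-holomorphic spheres and discs have area at least $E'$.

\smallskip
{\em Step 1: suspension.} Embed $S^k$ as a Lagrangian in a closed K\"ahler manifold
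$(Q,\omega_Q,J_Q)$, for instance as the real locus of a quadric. Let $L_{s,t}$,
$t\in[0,1]$, be the homotopy, and let
$$\hat\Lambda=\{(x,s,t)\,|\,s\in S^k,\ x\in L_{s,t}\}\subset M\times Q\times[0,1].$$
Denote its slices by $\Lambda_t\subset X:=M\times Q$. The given trivialization
extends to $\hat\Lambda\simeq S^k\times[0,1]\times T^n$, and we fix a product spin
structure.

The pullback of $\omega$ is exact on $\Lambda_0$, hence on $\hat\Lambda$. Let
$\theta$ be a primitive. Its restriction to each $L_{s,t}$ is closed, and the class
of this restriction in $H^1(T^n;\R)$ is constant because the flux vanishes. After
subtracting a closed form pulled back from $T^n$ and an exact form, we may assume
that $\theta$ restricts to zero on each $L_{s,t}$. Then $-\theta$ extends to a
$1$-form $\kappa$ on $M\times Q\times[0,1]$ which vanishes on $TM$. For every $R$,
the closed form
$$\hat\Omega=\omega+d\kappa+R\,\omega_Q$$
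vanishes on $\hat\Lambda$. Let $\Omega_t$ be its restriction to $X\times\{t\}$.

Choose $\omega$-compatible structures $J_{y,t}$, for $(y,t)\in Q\times[0,1]$, with
$J_{s,0}=J_s$ for $s\in S^k$ and $J_{y,1}=J'$. Equip $X$ with
$\tilde J_t=J_{y,t}\oplus J_Q$. Since $d\kappa$ vanishes on pairs of vectors in
$TM$, there is a constant $C$ such that
$$|d\kappa(\xi,\tilde J_t\xi)|\le C(|\xi_M||\xi_Q|+|\xi_Q|^2)$$
for all $\xi=(\xi_M,\xi_Q)$. So for large $R$,
\begin{equation}\label{eq:tame}
\Omega_t(\xi,\tilde J_t\xi)\ge\tfrac12\bigl(|\xi_M|^2+R|\xi_Q|^2\bigr).
\end{equation}
Thus $\Omega_t$ is symplectic, it tames $\tilde J_t$, and $\Lambda_t$ is Lagrangian.

The kernel of $\hat\Omega$ is a line field transverse to the slices. It is tangent
to $\hat\Lambda$, because $\hat\Lambda$ is isotropic of the largest possible
dimension. Following this line field gives a symplectomorphism
\begin{equation}\label{eq:sympl}
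(X,\Omega_0,\Lambda_0)\simeq(X,\Omega_1,\Lambda_1).
\end{equation}

\smallskip
{\em Step 2: small discs are vertical.} The projection $X\to Q$ is holomorphic and
maps $\Lambda_t$ to $S^k$. The areas of non-constant holomorphic spheres and discs
in $(Q,S^k)$ are bounded below. By \eqref{eq:tame}, for large $R$ every stable disc
on $\Lambda_t$ of area less than $E'$ lies in a fiber $M\times\{s\}$ with
$s\in S^k$.

It follows that $\Lambda_1$ bounds no non-constant stable disc of area less than
$E'$. For $\Lambda_0$, the least area is $E$, and the discs of that area form the
given parametrized moduli space. They are regular in $X$. Indeed, the $Q$-component
of the linearized operator is the $\bar\partial$-operator of a constant disc, which
is surjective with kernel $T_sS^k$. Restricting the $Q$-component of the variation
to this kernel leaves exactly the linearization of the parametrized problem.

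\smallskip
{\em Step 3: comparing obstructions.} By (a), $\bb=0$ solves \eqref{eq:MC} for
$\Lambda_1$. Now let $\bb$ be any odd element of positive valuation for $\Lambda_0$.
We have $\m_{2,0}(\bb,\bb)=0$ by graded commutativity. The terms
$\sT^{\Omega_0(\beta)}\m_{l,\beta}(\bb,\dots,\bb)$ with $\beta\ne0$ and $l\geq 1$
have valuation greater than $E$. Hence the coefficient of $\sT^E$ in \eqref{eq:MC}
is the sum of an exact form and $\sum_{\Omega_0(\beta)=E}\m_{0,\beta}$. The latter
is not exact, by (b) and the assumption $ev_*[\M_1]\neq 0$.

So $\Lambda_1$ is unobstructed modulo $\sT^{E'}$ and $\Lambda_0$ is not. This
contradicts \eqref{eq:sympl}.
\end{proof}

We return to the spheres $\sigma_p$ and the ball $\BB$ of \S\ref{ss:sphere}. Recall
that $\BB$ depends only on $n$, $k$ and $A$. We call a closed manifold $M$
{\em large} if it is equipped with a Darboux ball containing the closed
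$2\sqrt A$-neighborhood of $\BB$, and with a compatible $J_M$ such that $J_M=J_0$ on
that neighborhood and all non-constant $J_M$-holomorphic spheres have area greater
than $A$. Every closed symplectic manifold with a Darboux ball becomes large when
$\omega$ is multiplied by a large constant. We also regard $M=\C^n$, with
$J_M=J_0$, as large. In either case we view $\sigma_p$ as a family of tori in $M$.

\begin{corollary}\label{cor:persist}
Let $M$ be large and $-a<p<0$. Every exact family over $S^k$ which is freely
homotopic, through exact families, to a nonzero multiple of $\sigma_p$ contains a
torus bounding a non-constant $J_M$-holomorphic disc of area at most $E=a+p$.
\end{corollary}

\begin{proof}
First let $M$ be closed. Extend $J_{c,p}$ by $J_M$ outside $\BB$. A connected
holomorphic curve which meets $\BB$, has its boundary (if any) in $\BB$, and leaves
the $2\sqrt A$-neighborhood of $\BB$ has area at least $\pi A>E$, by the
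monotonicity inequality. A non-constant sphere cannot lie inside the Darboux ball,
and a sphere disjoint from $\BB$ is $J_M$-holomorphic. Hence there are no
non-constant spheres of area at most $E$, and the discs of area at most $E$ are
those of Proposition \ref{prop:least}.

Represent the $d$-th multiple of $\sigma_p$ by $\sigma_p\circ g$, where $g:S^k\to S$
has degree $d\ne0$ and is transverse to the projection $\M\to S$. The moduli space
for the pulled back family is the fiber product $g^*\M$. It is regular by
transversality, and carries the fiber product orientation. The projection
$g^*\M_1\to\M_1$ has degree $d$, so
$$ev_*[g^*\M_1]=d\cdot ev_*[\M_1]\neq0.$$
The claim follows from Proposition \ref{prop:persist} with $J'=J_M$.

If $M=\C^n$, the given homotopy lies in a ball. Embed a sufficiently big ball in a
flat complex torus, and apply the closed case. The resulting disc lifts to $\C^n$.
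\end{proof}

\begin{corollary}\label{cor:order}
In $\C^n$, the sphere $\sigma_p$ has infinite order for all $p\in(-a,0]$.
\end{corollary}

\begin{proof}
Let $p<0$. All non-constant $J_0$-holomorphic discs on $T(b,a_1,\dots,a_{n-1})$ have
area at least $a>E$. By Corollary \ref{cor:persist}, no nonzero multiple of
$\sigma_p$ is homotopic to the constant family at this torus.

Suppose now that $\sigma_0\circ g$ extends to an exact family $(L_s)$ over the ball
$D^{k+1}$, for some $g$ of nonzero degree. Choose Weinstein neighborhoods of the
$L_s$ depending smoothly on $s$. For $p<0$ close to zero and $s\in S^k$, the torus
$\sigma_p(g(s))$ is the graph of a small closed $1$-form on $L_s$, whose cohomology
class does not depend on $s$. Using a partition of unity on $D^{k+1}$, extend these
to small closed $1$-forms in the same class on all the $L_s$. Their graphs form an
exact family extending $\sigma_p\circ g$, which contradicts the first case.
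\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Take $k=2N-2$, so that $r=1$ and $p=b-Na$. The sphere $\sigma_p$ has infinite order
for $-a<p\le0$ by Corollary \ref{cor:order}, and extends over $D$ for $0<p\le a$.

Given a non-monotone product torus, let $a$ be the area of a smallest factor and
$b>a$ the area of another factor, and take $N=\lceil b/a\rceil$. Permuting the
factors does not change the Hamiltonian isotopy class. So $\sigma_{b-Na}$ gives an
element of infinite order in $K_{2N-2}$.
\end{proof}

\subsection{Infinite generation}\label{ss:infinite}
Write $\ba\simeq\ba'$ if $\ba$ and $\ba'$ have the same minimal entry, this entry
occurs the same number of times in both, and $\Gamma(\ba)=\Gamma(\ba')$. Chekanov
\cite{Ch} proved that $T(\ba)$ and $T(\ba')$ are then Hamiltonian isotopic. By
Chekanov and Schlenk \cite{CS}, the isotopy can be performed in any ball centered
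at the origin whose capacity exceeds both $\min a_i+\sum a_i$ and
$\min a'_i+\sum a'_i$.

\begin{lemma}\label{l:dense}
Let $\ba^0\in\R^n_{>0}$ have minimal entry $a$, with $\Gamma=\Gamma(\ba^0)$
non-cyclic, and let $k\ge1$. There is $A$ with the following property. For every
$\epsilon\in(0,a)$, there are $a_1,\dots,a_{n-1}$ satisfying \eqref{eq:params} and
$p\in(-a,-a+\epsilon)$ such that $(b,a_1,\dots,a_{n-1})\simeq\ba^0$.
\end{lemma}

\begin{proof}
Let $m$ be the multiplicity of $a$ in $\ba^0$, and let $d_1,\dots,d_h$ be a basis of
$\Gamma$ consisting of positive numbers. Then $2\le h\le n-m$. The ratio $d_1/d_2$
is irrational. By Euclid's algorithm, we can replace $d_1,d_2$ with another basis
of their span such that $0<d_1<\epsilon$. Let $j=\lceil k/2\rceil$. Adding a multiple
of $d_1$ to $d_2$, we can also arrange that
$$d_2=(j-1)a+E\qquad\text{with } 0<E<\epsilon.$$

Take $a_1=a$ and $a_2=a+d_1$. For the remaining $n-3$ numbers $a_i$, take $m-1$
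copies of $a$, the numbers $a+d_3,\dots,a+d_h$, and $n-m-h$ copies of $a+d_1$. These
are bounded independently of $\epsilon$. With $p=E-a$, formula \eqref{eq:b} gives
$$b=a+d_2\quad\text{if }k=2j,\qquad b=a+d_1+d_2\quad\text{if }k=2j-1.$$
In both cases the minimum $a$ occurs $m$ times, and the differences generate
$\Gamma$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $M$ be large and $L\in\LL(M)$. Suppose that $\HH(L)$ contains spheres $\sigma_p$
of dimension $k$ with $p<0$ and with $E=a+p$ arbitrarily small. Then $K_k(L)$ is not
contained in a finitely generated subgroup of $\pi_k\HH(L)$, and has infinite rank
if $k\geq 2$.
\end{proposition}

\begin{proof}
Join each of these spheres to $L$ by a path in $\HH(L)$. Since the spheres are
null-homotopic in $\LL(\BB)$, we obtain elements of $K_k(L)$. If either conclusion
failed, some finitely generated subgroup $\Pi\subset\pi_k\HH(L)$ would contain a
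nonzero multiple of each of these elements.

Represent a finite set of generators of $\Pi$ by exact families which are constant
near the base point. The tori in these families form a compact subset
$Y\subset\LL(M)$, and every element of $\Pi$ is represented by an exact family with
values in $Y$. By Gromov compactness, there is $\hbar>0$ such that every
non-constant $J_M$-holomorphic disc with boundary on a torus in $Y$ has area at
least $\hbar$. This contradicts Corollary \ref{cor:persist} once $E<\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
By Lemma \ref{l:dense}, Chekanov's theorem and \eqref{eq:sigma}, the hypothesis of
Proposition \ref{prop:criterion} holds for $M=\C^n$ and $L=T(\ba)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
By isotopy extension with parameters, there is a Serre fibration
$G\to\Ham_c(\R^{2n})\to\HH(L)$. The second map is trivial on homotopy groups.
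Indeed, let $(\phi_s)$ be a based sphere in $\Ham_c(\R^{2n})$ and $v\neq 0$ a vector.
Then $\phi_s(L+tv)-tv$ is a based homotopy through exact families, and it becomes
constant once $L+tv$ is disjoint from the supports of the $\phi_s$. So $\pi_k\HH(L)$
injects into $\pi_{k-1}G$. For $k=1$ this map is an isomorphism, since
$\Ham_c(\R^{2n})$ is connected. Now apply Theorem \ref{thm:infinite}.
\end{proof}

\begin{remark}
Irrational areas are not needed to obtain knotted spheres in all degrees. For every
$j\geq 1$, we have $(j+1,1,2)\simeq(j+2,1,2)\simeq(1,2,2)$. The first two triples
correspond to $p=0$ for $k=2j$ and $k=2j-1$ respectively. By Corollary
\ref{cor:order}, all the groups $K_k(T(1,2,2))$, $k\geq 1$, are infinite.
\end{remark}

\subsection{Compact examples}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
(1) It is equivalent to consider $T(\ba)$ in $(M,\omega/t)$. The parameters in
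Lemma \ref{l:dense} are bounded. So all the corresponding spheres lie in one ball
$\BB$, and by \cite{CS} they are joined to $T(\ba)$ by Hamiltonian isotopies inside
one fixed ball. For small $t$, the manifold $(M,\omega/t)$ is large and its Darboux
ball contains these isotopies. Proposition \ref{prop:criterion} applies.

(2) Let $k=2j$ and $a=A=1$. Rescale $\omega$ so that $M$ is large, using the toric
Darboux ball at a fixed point. Let $\alpha\ne\alpha'$ be the areas of the two
factors. We may choose the scaling so that $\alpha,\alpha'>j+2$ and
$(\alpha-2)/(\alpha'-2)$ is irrational. The moment polytope is
$[0,\alpha]\times[0,\alpha']$. Consider the boundary $\ell$ of the rectangle
$[1,\alpha-1]\times[1,\alpha'-1]$, parametrized counterclockwise from $(1,1)$ by arc
length $\vartheta\in\R/2(\alpha+\alpha'-4)\Z$.

Recall that a {\em symmetric probe} is a segment of rational slope which meets the
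boundary of the polytope at interior points of two facets, and is integrally
transverse to both. Two points of such a probe at equal distance from its two ends
have Hamiltonian isotopic fibers \cite{ABM,BrProbes}. The probes of slope $-1$ and
$+1$ relate the points of $\ell$ exchanged by the reflections
$$\vartheta\mapsto-\vartheta\qquad\text{and}\qquad
\vartheta\mapsto2(\alpha-2)-\vartheta$$
respectively, provided that neither point is a corner of $\ell$. (This is the
billiard picture of \cite{BK}.)

The composition of these reflections is an irrational rotation. Choose a point of
$\ell$ whose orbit under the two reflections avoids the corners, and let $L$ be the
fiber over it. The orbit is dense, so it contains points $(j+E,1)$ with $E>0$
arbitrarily small. The fiber over such a point is the product torus $T(j+E,1)$ in
the Darboux ball, which corresponds to $p=E-1$ in \eqref{eq:sigma}. Again
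Proposition \ref{prop:criterion} applies.
\end{proof}

\end{document}
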